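\documentclass[12pt,oneside]{article}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\newcommand{\mR}{\mathbb R}
\newcommand{\mH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\QI}{\mathrm{QI}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Claim}{Claim}

\title{Quasi-isometric rigidity for hyperbolic groups with positive first $L^2$-Betti number.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a hyperbolic group with positive first $L^2$-Betti number is quasi-isometrically rigid, unless it is Fuchsian or acts on a real tree whose arc stabilizers are invisible to its $\ell^2$-cohomology. No model geometry is assumed, and the boundary may have any dimension and any conformal dimension. The proof bounds the Dirichlet energy of a function on the boundary by a homeomorphism invariant. As an application, every hyperbolic group is a quasiconvex subgroup of a rigid one.
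\end{abstract}

\section{Introduction.}

Lafont [15] proved quasi-isometric rigidity for simple, thick hyperbolic P-manifolds of dimension $3$. These spaces are assembled from chambers, which are compact hyperbolic $3$-manifolds with totally geodesic boundary. The topology at infinity locates the chambers, and the rigidity of each chamber comes from a reflection argument in $\mH^3$. His paper ends by asking what survives when the chambers are only negatively curved.

A $3$-dimensional chamber has negative Euler characteristic, hence positive first $L^2$-Betti number. We show that this inequality is a source of rigidity in its own right, for hyperbolic groups that have nothing to do with manifolds or with constant curvature. Our tool is a way of controlling the Dirichlet energy of a function on the boundary at infinity through the topology of its level sets. This section contains the definitions and statements. Section 2 proves the energy estimate, section 3 deduces the rigidity results, and section 4 describes what is left open.

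\subsection{Rigid groups and their boundaries.}

\begin{Def}
A finitely generated group is {\it rigid} if it acts properly and cocompactly on a connected, locally finite graph $Y$ such that every quasi-isometry of $Y$ is at finite distance from an automorphism.
\end{Def}

Among hyperbolic groups, theorems of this kind are known for quaternionic and Cayley hyperbolic lattices, with the symmetric space in place of $Y$ (Pansu [24]), and for Fuchsian buildings (Bourdon-Pajot [6], Xie [28]). They are also known for hyperbolic manifolds with geodesic boundary (Frigerio [11], Bonk-Kleiner-Merenkov [2]), for P-manifolds [15], [16], and for the topologically rigid groups of Kapovich-Kleiner [14]. For planar boundaries see Merenkov [22] and Ha\"issinsky-Luo [13]. Each of these arguments starts from a special model space or a special boundary. Our hypothesis is cohomological. We write $b_1^{(2)}(G)$ for the first $L^2$-Betti number, the von Neumann dimension of $H^1(G,\ell^2G)$ (see [18]).

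\begin{Def}
A subgroup $H\leq G$ is {\it null} if the restriction map from $H^1(G,\ell^2G)$ to the reduced cohomology $\overline H^1(H,\ell^2G)$ is zero.
\end{Def}

Finite and two-ended subgroups are null, and so are subgroups of null subgroups.

From now on $G$ is a non-elementary hyperbolic group. Its boundary $Z$ carries a visual metric $d$ of diameter $1$ and an Ahlfors regular measure $\mu$ (Coornaert [10]). We regard the quasi-isometry group $\QI$ of $G$ as a group of homeomorphisms of $Z$.

For each $n\geq 0$ choose a maximal $2^{-n}$-separated subset of $Z$. Its points give the vertices of {\it level} $n$ of a graph $X$. A vertex $x$ of level $n$ has a center $z_x$, a radius $r_x=2^{-n}$, and a ball $B_x=B(z_x,r_x)$. We write $\lambda B_x=B(z_x,\lambda r_x)$. Distinct vertices $x,y$ are adjacent if their levels differ by at most one and $2B_x$ meets $2B_y$. This graph has bounded valence and is quasi-isometric to $G$ (Bourdon-Pajot [7]). For $h:X\to\mR$, let $\nabla h(x)$ be the maximum of $|h(x)-h(y)|$ over the neighbors $y$ of $x$.

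\begin{Def}
Let $\cA$ be the space of continuous functions $u:Z\to\mR$ such that $\sum_x\osc(u,2B_x)^2<\infty$. Two points of $Z$ are {\it equivalent} if every function in $\cA$ takes the same value at both. We call the equivalence classes simply {\it classes}, and write $\bar Z$ for the quotient space.
\end{Def}

This is a variant of the $\ell_p$-equivalence relation studied by Bourdon-Kleiner [5]. The classes can be large. For instance, the limit set of a quasiconvex subgroup with $b_1^{(2)}=0$ and connected boundary lies in a single class.

\begin{Def}
For $u\in\cA$, let $h(x)$ be a $\mu$-median of $u$ on $B_x$. We call $h$ the {\it median extension} of $u$, and define the {\it Dirichlet energy}
$$\cD(u)=\sum_x\nabla h(x)^2<\infty.$$
A {\it crossing} of $u$ is a pair $(I,K)$, where $I$ is a closed dyadic interval and $K$ is a component of $u^{-1}(I)$ with $u(K)=I$. The {\it topological energy} of $u$ is
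$$\cT(u)=\sum_{(I,K)}|I|^2,$$
the sum being taken over all crossings.
\end{Def}

A quasi-isometry can distort $\cD$ by an amount depending on its constants. In contrast, $\cT(u\circ f)=\cT(u)$ for every homeomorphism $f$.

\subsection{Statement of results, outlines of proofs.}

Our main estimate is the following.

\begin{Thm}
Suppose that $Z$ is connected and has no local cut points. There is a constant $C$ such that
$$\cD(u)\leq C\,\cT(u)<\infty\qquad\text{for all }u\in\cA.$$
\end{Thm}

The reason is that a pair of functions in $\cA$ maps $Z$ onto a set of zero area in the plane. Hence most level sets of $u$ break into small pieces, and each place where $u$ spends energy produces a crossing of its own. The difficulty is that $\cA$ need not separate points, so that a suitable second function may not exist. We show that at each place and scale the obstruction is confined to the vicinity of a {\it single} class, on which $u$ is constant.

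Sums like $\cT$ occur in persistent homology, and the finiteness assertion is close to an estimate of Cohen-Steiner, Edelsbrunner, Harer and Mileyko [9]. The idea of proving rigidity with an invariant that ignores quasisymmetry constants appears in the carpet modulus of Bonk-Merenkov [3], which is built from peripheral circles. The new point is the lower bound for $\cT$, which needs no peripheral structure and no planarity.

\begin{Thm}[Quasi-isometry rigidity]
Let $G$ be a hyperbolic group with $b_1^{(2)}(G)>0$. Then at least one of the following holds:
\begin{enumerate}
\item $G$ acts properly and cocompactly on $\mH^2$;
\item $G$ acts isometrically on a real tree, with no global fixed point and with null arc stabilizers;
\item $G$ is rigid.
\end{enumerate}
\end{Thm}

In particular, a non-Fuchsian hyperbolic group with $b_1^{(2)}>0$ is rigid if all its isometric actions on real trees have fixed points. To prove the theorem, we observe that by Theorem 1.1 the whole $\QI$-orbit of a function in $\cA$ has bounded Dirichlet energy. If $\bar Z$ has no cut point, this forces all quasi-isometries to have the same constants. If $\bar Z$ has a cut point, we obtain the tree.

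As usual, rigidity describes all the groups quasi-isometric to $G$.

\begin{Thm}
Let $G$ be a hyperbolic group with $b_1^{(2)}(G)>0$ satisfying neither (1) nor (2). There is a locally finite graph $Y$ on which every finitely generated group quasi-isometric to $G$ acts properly and cocompactly. All these groups are measure equivalent to $G$, and their $L^2$-Betti numbers are proportional to those of $G$.
\end{Thm}

Finally, the hypotheses put no restriction on the geometry that $G$ can contain.

\begin{Thm}
Let $H$ be a hyperbolic group which is not virtually a free group or a surface group. Let $h_1,\dots,h_k$ be nontrivial generators, no two equal or inverse to each other, and let $q>6k+6$. Then
$$G=\big\langle H,a,b,c\ \big|\ a^2,\ b^2,\ c^2,\ (ab)^q,\ (bc)^q,\ (ca)^q,\ (ah_i)^q,\ (bh_i)^q,\ (ch_i)^q\ \ (i\leq k)\big\rangle$$
is a rigid hyperbolic group containing $H$ as a quasiconvex subgroup. In particular, every hyperbolic group is a quasiconvex subgroup of a rigid one.
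\end{Thm}

\section{The main theorem.}

In this section $Z$ is connected and has no local cut points. The letters $C,c$ denote positive constants which never depend on the function or the vertex under consideration. We use four standard facts, valid for some $L\geq1$.

\begin{itemize}
\item[(a)] Balls of radius $r\leq1$ have measure comparable to $r^Q$. Here $Q\geq1$, because $Z$ is connected.
\item[(b)] Any two points $a,b$ are joined by an arc of diameter at most $Ld(a,b)$ (Bonk-Kleiner [1]).
\item[(c)] Any two points at distance $\rho$ from a point $z$ are joined by an arc on which $\rho/L\leq d(\cdot,z)\leq L\rho$ (Mackay [20]).
\item[(d)] For every $z\in Z$ and $0<r\leq1$ there is $g\in G$ such that, up to a factor $L$,
$$d(ga,gb)\asymp\frac{r\,d(a,b)}{(r+d(a,z))(r+d(b,z))}\qquad(a,b\in Z).$$
This is the change of basepoint formula for visual metrics.
\end{itemize}

Let $X_j(x,\lambda)$ be the set of vertices lying $j$ levels deeper than $x$, with center in $\lambda B_x$. Given $y$ and $j$, the number of $x$ with $y\in X_j(x,\lambda)$ is bounded in terms of $\lambda$ alone. For $h:X\to\mR$ define $\omega=\omega_h$ by
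$$\omega(x)^2=\sum_{j\geq0}2^{-j/2}\sum_{y\in X_j(x,100L)}\nabla h(y)^2 .$$
The preceding count and (b) give, respectively,
\begin{equation}
\sum_x\omega(x)^2\leq C\sum_x\nabla h(x)^2,\qquad
|h(x)-h(y)|\leq C\omega(x)\ \text{ for }y\in X_0(x,20).
\end{equation}

Our first lemma is a version of the usual estimate relating capacity and Hausdorff content.

\begin{Lem}
Let $h:X\to\mR$, $x\in X$ and $t\geq1$. There is a set $E$ of vertices, with $\sum_{w\in E}r_w\leq r_x/t^2$, having the following property. If $r_y\leq r_x$ and $z_y\in11B_x$, and no $w\in E$ satisfies both $r_w\geq r_y$ and $z_y\in B_w$, then $|h(y)-h(x)|\leq Ct\,\omega(x)$.
\end{Lem}

\begin{proof}
Let $E$ consist of the $w\in X_j(x,100L)$, $j\geq0$, with $\nabla h(w)>t2^{-j/4}\omega(x)$. Such a vertex has $r_w\leq r_x2^{-j/2}\nabla h(w)^2/(t\omega(x))^2$, and summing gives the bound on the radii. (If $\omega(x)=0$, then $E$ is empty.)

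Given $y$, choose vertices $y_0,y_1,\dots,y_j=y$, with $y_i$ lying $i$ levels deeper than $x$ and $z_y\in B_{y_i}$. Consecutive ones are adjacent, and none is in $E$. Hence $|h(y)-h(y_0)|\leq Ct\omega(x)$. Now apply (1) to $y_0$.
\end{proof}

\begin{Lem}
Let $h$ be the median extension of $u\in\cA$, and fix $c_0>0$. Let $K$ be either a continuum of diameter at least $r_x$ meeting $5B_x$, or a subset of $B_x$ of measure at least $c_0\mu(B_x)$. Then some $a\in K$ satisfies $|u(a)-h(x)|\leq C\omega(x)$, where $C$ depends on $c_0$.
\end{Lem}

\begin{proof}
In the first case $K$ has a subcontinuum in $10B_x$ of diameter at least $r_x/2$. So in both cases, using (a) in the second, the balls $2B_w$ with $w\in E$ cannot cover $K\cap10B_x$ once $t$ is large enough. Take an uncovered point $a$, and apply Lemma 2.1 to vertices $y$ with $a\in B_y$ and $r_y\to0$.
\end{proof}

Next we record some properties of $\cA$. The factor $2$ in its definition can be replaced by any larger constant, because $\lambda B_x$ is contained in $2B_{x'}$ for a vertex $x'$ at bounded distance from $x$. If $f\in\QI$ is induced by a quasi-isometry $F$ of $X$, then $f(2B_x)\subset\lambda B_{F(x)}$ for some $\lambda$, and $F$ is boundedly many-to-one. Thus $\QI$ preserves $\cA$ and permutes the classes. Also, $\cA$ is closed under maxima, minima and postcomposition with Lipschitz functions.

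\begin{Lem}
If $K_0,K_1$ are compact and no point of $K_0$ is equivalent to a point of $K_1$, there is $v\in\cA$, with values in $[0,1]$, equal to $0$ near $K_0$ and to $1$ near $K_1$. Every class is a continuum.
\end{Lem}

\begin{proof}
The first assertion is clear for two points. It follows in general by compactness, taking finitely many maxima and minima.

Classes are closed. Suppose that a class $\Sigma$ is disconnected. Choose an open set $O$ which contains part but not all of $\Sigma$, with $\partial O\cap\Sigma=\emptyset$. Take $v\in\cA$ equal to $1$ on $\Sigma$ and to $0$ near $\partial O$. By (b), $v$ vanishes on every sufficiently small ball meeting both $O$ and its complement. Hence $v\mathbf 1_O\in\cA$. This function is not constant on $\Sigma$, a contradiction.
\end{proof}

We can now deal with the easy half of Theorem 1.1.

\begin{Prop}
If $u\in\cA$, then $\cT(u)<\infty$.
\end{Prop}

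\begin{proof}
Given a crossing $(I,K)$, choose $a\in K$ mapping to the midpoint of $I$. Let $x$ be a vertex of least level with $a\in B_x$ and $\osc(u,3LB_x)<|I|/2$. By (b), $B_x\subset K$, and $u(B_x)$ lies in the interior of $I$. So $x$ and $|I|$ determine the crossing. The level of $x$ is positive, and its minimality gives $|I|\leq2\osc(u,10LB_x)$. Summing a geometric series at each vertex, we get $\cT(u)\leq C\sum_x\osc(u,10LB_x)^2$.
\end{proof}

The other half needs two more lemmas. Fix $\lambda=40L$.

\begin{Lem}
For all $N$ and $\epsilon\in(0,1)$ there is $\epsilon'>0$ with the following property. Let $F\subset Z$ have at most $N$ points. Any two points of $10B_x$ at distance at least $\epsilon r_x$ from $F$ are joined by a path in $\lambda B_x$ at distance at least $\epsilon'r_x$ from $F$.
\end{Lem}

\begin{proof}
Write $F=\{z_1,z_2,\dots\}$, and set $\rho_1=\epsilon r_x/10L$ and $\rho_{i+1}=\rho_i/10L^2$. Start with an arc given by (b). At the $i$-th step, replace the part of the path between its first and last points at distance $\rho_i$ from $z_i$, if there are any, by an arc given by (c). The new path is at distance at least $\rho_i/L$ from $z_i$, and lies within $2L\rho_i$ of the old one. The later steps together move it by less than $\rho_i/2L$.
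\end{proof}

The next lemma supplies cutoff functions away from one class. It is the only step in this section that uses the group action.

\begin{Lem}
For every $\theta\in(0,1)$ there are $\Lambda\geq2\lambda$, an integer $n_0$, and numbers $\sigma_j\to0$ with the following property. For every $x$ of level at least $n_0$ there are a class $\Sigma$, not contained in $2\lambda B_x$, and a continuous $v:Z\to[0,1]$, such that:
\begin{itemize}
\item $v=0$ outside $\Lambda B_x$;
\item $v(a)=1$ whenever $a\in\lambda B_x$ and $d(a,\Sigma)\geq\theta r_x$;
\item $\sum_{y\in X_j(x,2\Lambda)}\osc(v,B_y)^2\leq\sigma_j$ for all $j$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $g$ be given by (d) for the ball $B_x$, and choose $z'$ with $d(z',z_x)\geq1/2$. The formula in (d) gives a constant $c_1>0$ such that, for $x$ of large level:
\begin{itemize}
\item $gz'$ is at distance at least $c_1$ from $g(2\lambda B_x)$;
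\item $d(ga,gb)\geq c_1\theta$ whenever $a\in\lambda B_x$ and $d(a,b)\geq\theta r_x$;
\item $g(Z-\Lambda B_x)$ has diameter at most $2L/\Lambda$, for every $\Lambda$.
\end{itemize}

For each $\eta\in Z$, Lemma 2.3 provides $v_\eta\in\cA$, with values in $[0,1]$, which vanishes on an open neighborhood $U_\eta\subset B(\eta,c_1)$ of $\eta$ and equals $1$ at all points at distance at least $c_1\theta$ from the class $[\eta]$. Fix a finite subcover of $\{U_\eta\}$. Choose $\Lambda$ so that $2L/\Lambda$ is less than its Lebesgue number, and $n_0$ so large that $z'\notin\Lambda B_x$. Then $g(Z-\Lambda B_x)$ lies in some member $U_\eta$ of the subcover. Put $\Sigma=g^{-1}[\eta]$ and $v=v_\eta\circ g$.

Since $d(\eta,gz')<c_1$, the point $g^{-1}\eta\in\Sigma$ is outside $2\lambda B_x$. The first two properties of $v$ are immediate. On $3\Lambda B_x$, the map $g$ multiplies distances by $1/r_x$, up to a factor depending on $\Lambda$. So the sum in the third property is at most a constant times $\sum\osc(v_\eta,C_\Lambda B_{y'})^2$, taken over the vertices $y'$ of level $j$. This tends to zero as $j\to\infty$, for each of the finitely many $v_\eta$.
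\end{proof}

\begin{proof}[Proof of Theorem 1.1]
Let $u\in\cA$, with median extension $h$. We first choose constants, none of which depends on $u$.

By (a) there is $c_0>0$ with the following property. If $x'$ is equal or adjacent to $x$, a subset of $B_{x'}$ of measure at least $\mu(B_{x'})/4$ has relative measure at least $c_0$ in some $B_y$ with $y\in X_j(x,10)$, whatever the value of $j$. Let $C_0\geq1$ serve as the constant in Lemma 2.2 for this $c_0$, and in the second inequality of (1). Put $\delta=1/(1000C_0)$. By (1), for each $\kappa\geq1$ there is $M(\kappa)$ such that
\begin{equation}
\sum_x\ \sum_{y\in X_j(x,2\kappa)}\omega(y)^2\leq\tfrac14M(\kappa)\,\cD(u)\qquad\text{for all }j.
\end{equation}

Set $N=M(\lambda)/\delta^2$. Choose $\epsilon$ so that $N$ balls of radius $2\epsilon r_x$ always have total measure less than $\mu(B_{x'})/4$, for $x'$ as above. Let $\epsilon'$ be given by Lemma 2.4, and choose $k$ with $\theta:=2^{-k}<\min(\epsilon,\epsilon')$. Apply Lemma 2.5 to get $\Lambda$, $n_0$ and $\sigma_j$. Finally, choose $l$ with $2C_0\sqrt{\sigma_lM(\Lambda)}<1/80$, and then $\tau\in(0,1/80)$ with $2\tau|X_l(x,2\Lambda)|<1/80$ for all $x$.

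Call $x$ {\it regular} if its level is at least $n_0$, if $m:=\nabla h(x)>0$, and if
$$\sum_{y\in X_k(x,2\lambda)}\omega(y)^2\leq M(\lambda)m^2,\qquad
\sum_{y\in X_l(x,2\Lambda)}\omega(y)^2\leq M(\Lambda)m^2 .$$
By (2), the vertices violating one of these two inequalities contribute at most $\cD(u)/2$ to the Dirichlet energy. Those of level less than $n_0$ contribute at most $C\osc(u,Z)^2$. This is at most $C\cT(u)$, since $u(Z)$ contains a dyadic interval of a quarter of its length or more, and a path crosses that interval. It remains to prove
\begin{equation}
\sum_{x\text{ regular}}\nabla h(x)^2\leq C\,\cT(u).
\end{equation}
Fix a regular $x$, and let $\Sigma$ and $v$ be given by Lemma 2.5.

\begin{Claim}
There are two paths $P_1,P_2$ in $\lambda B_x$, at distance at least $\theta r_x$ from each other and from $\Sigma$, such that each interval $u(P_i)$ has length at least $m/20$.
\end{Claim}

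Call $y\in X_k(x,2\lambda)$ {\it rough} if $\omega(y)>\delta m$. There are at most $N$ rough vertices; let $F$ be the set of their centers. Among $x$ and its neighbors there are vertices $x^-,x^+$ with $h(x^-)=\alpha$ and $h(x^+)=\alpha+m$, for some $\alpha$. By the definition of a median, $\{u\leq\alpha\}$ fills at least half of $B_{x^-}$, and $\{u\geq\alpha+m\}$ fills at least half of $B_{x^+}$.

Remove the $2\epsilon r_x$-neighborhood of $F$ from these two sets. By the choice of $\epsilon$ and $c_0$, what remains has relative measure at least $c_0$ in balls $B_{y^-}$ and $B_{y^+}$, with $y^\pm\in X_k(x,10)$. The centers of $y^\pm$ are at distance at least $\epsilon r_x$ from $F$. In particular $y^\pm$ are not rough, and Lemma 2.2 gives
$$h(y^-)\leq\alpha+C_0\delta m,\qquad h(y^+)\geq\alpha+m-C_0\delta m .$$

Join these centers by a path $\gamma$ as in Lemma 2.4. Choose times $t_0<\dots<t_n$ and vertices $y^-=y_0,y_1,\dots,y_n=y^+$ of $X_k(x,2\lambda)$ with $\gamma(t_i)\in B_{y_i}$ and $\gamma[t_i,t_{i+1}]\subset2B_{y_i}$. No $y_i$ is rough, so $|h(y_i)-h(y_{i+1})|\leq\delta m$.

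Let $J$ be one of the three intervals
$$\alpha+m[0.1,\,0.2],\qquad\alpha+m[0.45,\,0.55],\qquad\alpha+m[0.8,\,0.9].$$
There is a subsequence $y_i,y_{i+1},\dots,y_j$ on which $h$ stays within $\delta m$ of $J$, with $h(y_i)\leq\min J$ and $h(y_j)\geq\max J$. Put $P_J=\gamma[t_i,t_j]$. Its diameter is at least $\theta r_x$, since otherwise $y_i$ and $y_j$ would be adjacent. Lemma 2.2, applied at $y_i$ and at $y_j$, shows that $u(P_J)$ has length at least $m/20$.

If two of the paths $P_J$ came within $\theta r_x$ of each other, (1) would put the corresponding intervals within $(C_0+2)\delta m$ of each other, which is false. Suppose that $P_J$ comes within $\theta r_x$ of $\Sigma$. Then $\Sigma$ meets $3B_y$ for some $y$ in the subsequence. Now $\Sigma$ is a continuum leaving $2\lambda B_x$, and $u$ is constant on it. By Lemma 2.2, this constant is within $(C_0+1)\delta m$ of $J$. That can happen for at most one of the three intervals, and the other two give Claim 1.

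\begin{Claim}
Let $s=s(x)$ be the largest integral power of $2$ not exceeding $\tau m$. For $i=1,2$ there is a crossing $(I_i,K_i)$ with $|I_i|=s$, such that $K_i$ meets $P_i$ and $K_i\subset\Lambda B_x$.
\end{Claim}

The interval $u(P_i)$ contains at least $m/40s$ dyadic intervals $I$ of length $s$. For each of them, a subpath of $P_i$ maps onto $I$, so there is a crossing $(I,K_I)$ with $K_I$ meeting $P_i$. Suppose that no $K_I$ is contained in $\Lambda B_x$. Since $v=1$ on $P_i$, we then have $v(K_I)=[0,1]$. Therefore
$$\sum\big\{\osc(v,B_y):\ y\in X_l(x,2\Lambda),\ B_y\cap K_I\neq\emptyset\big\}\geq1 .$$

Each $K_I$ has diameter at least $r_x$. So if $B_y$ meets $K_I$, Lemma 2.2 shows that $h(y)$ is within $C_0\omega(y)$ of $I$. A given $y$ therefore occurs for at most $2+2C_0\omega(y)/s$ intervals $I$. Sum over $I$, multiply by $s$, and apply the Cauchy-Schwarz inequality:
\begin{align*}
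\frac m{40}&\leq\sum_{y\in X_l(x,2\Lambda)}\osc(v,B_y)\big(2s+2C_0\omega(y)\big)\\
&\leq2\tau m\,|X_l(x,2\Lambda)|+2C_0\sqrt{\sigma_lM(\Lambda)}\;m<\frac m{40}.
\end{align*}
This contradiction proves Claim 2.

\begin{Claim}
For each $s$, the number of regular $x$ with $s(x)=s$ is at most $C$ times the number of crossings $(I,K)$ with $|I|=s$.
\end{Claim}

If one of $K_1,K_2$ has diameter at least $\theta r_x/4$, charge $x$ to that crossing. Its diameter is comparable to $r_x$ and it lies in $\Lambda B_x$, so each crossing is charged boundedly often.

For the other vertices, choose one point in each crossing with $|I|=s$. This gives a finite set $S$. By Claim 1, $\Lambda B_x$ contains two points of $S$ at distance at least $\theta r_x/2$. Choose nested maximal $2^{-n}$-separated subsets $S_n\subset S_{n+1}$ of $S$, for $n\in\mathbb Z$. The ball $(\Lambda+1)B_x$ contains at least two points of $S_n$ when $2^{-n}\leq\theta r_x/8$, and at most one when $2^{-n}>2(\Lambda+1)r_x$. So it contains a point of $S_{n+1}-S_n$ with $2^{-n}$ comparable to $r_x$. Charge $x$ to this point. Again each point is charged boundedly often, which proves Claim 3.

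Since $\nabla h(x)\leq2s(x)/\tau$, Claim 3 gives (3). Together with Proposition 2.1, this proves the theorem.
\end{proof}

\section{Applications: rigidity results.}

\subsection{Quasi-isometry rigidity.}

In Propositions 3.1--3.3 we continue to assume that $Z$ is connected and has no local cut points. The quotient $\bar Z$ is then a locally connected metrizable continuum. By Lemma 2.3, preimages of its subcontinua are continua.

\begin{Prop}
If $b_1^{(2)}(G)>0$, then $\bar Z$ has more than one point. Moreover, the stabilizer in $G$ of a class with more than one point is null.
\end{Prop}

\begin{proof}
Let $\mathbf D$ be the Hilbert space of functions on $X$ with square-summable differential, modulo constants. Since $X$ is nonamenable, $\ell^2(X)$ is closed in $\mathbf D$. The quotient is a quasi-isometry invariant, and is identified with $H^1(G,\ell^2G)$ by transferring $h$ to $G$ and forming the cocycle $\gamma\mapsto h(\,\cdot\,\gamma)-h$.

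For vertices $x^+,x^-$, call {\it dipole} the element $h\in\mathbf D$ representing the functional $\phi\mapsto\phi(x^+)-\phi(x^-)$. Dipoles span a dense subspace. A dipole minimizes the norm among functions with the same value of $h(x^+)-h(x^-)$. Hence every component of a set $\{h>s\}$ contains $x^+$ or $x^-$, since otherwise replacing $h$ by $s$ on that component would decrease the norm.

Let $x$ be deeper than $x^\pm$, and let $y$ satisfy $r_y\leq r_x$ and $z_y\in3B_x$. We claim that $|h(y)-h(x)|\leq C\omega(x)$. For $s<h(y)$, follow a path in $\{h>s\}$ from $y$ to $x^+$ or $x^-$. Stop when it first reaches the level of $x$ or has its center outside $6B_x$. In the first case, $s\leq h(x)+C\omega(x)$ by (1).

In the second case apply Lemma 2.1 with $t=2$. If no vertex of the path satisfied its hypothesis, the balls $3B_w$, $w\in E$, would contain a chain from $3B_x$ to the complement of $6B_x$. Their radii are too small for this. So again $s\leq h(x)+C\omega(x)$. Applying the same argument to $-h$ proves the claim.

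It follows that a dipole has continuous boundary values $u\in\cA$, and that $h(x)-u(z_x)$ is square-summable. If $u$ is constant, then $h$ represents zero in cohomology. This cannot hold for all dipoles when $b_1^{(2)}(G)>0$.

Now let $H$ stabilize a class $\Sigma$ with more than one point. A coset $gH$ stays at bounded distance from the geodesics with both ends in $g\Sigma$. So the corresponding vertices $x$ satisfy $\kappa B_x\cap g\Sigma\neq\emptyset$, for some $\kappa$ depending on the coset. As $u$ is constant on $g\Sigma$, the function $h-u(g\Sigma)$ is square-summable on $gH$. Thus the cocycle of a dipole, restricted to $H$, is a coboundary on each coset. It is therefore a limit of coboundaries. By density, the same holds for every element of $\mathbf D$.
\end{proof}

\begin{Prop}
If $\bar Z$ has more than one point and no cut point, then all elements of $\QI$ are induced by quasi-isometries with the same constants.
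\end{Prop}

\begin{proof}
For a triple $\xi$ of distinct points of $Z$, let $\pi(\xi)\in G$ be a center of the corresponding ideal triangle. The map $\pi$ is symmetric and $G$-equivariant up to a bounded error $R$. A family of triples has bounded centers exactly when the points of its triples are uniformly separated.

Let $\cY$ be the space of triples of pairwise inequivalent points. For $\xi,\xi'\in\cY$ put
$$D(\xi,\xi')=\sup_{f\in\QI}d_G\big(\pi(f\xi),\pi(f\xi')\big)\in[0,\infty].$$

\begin{Claim}
Let $u\in\cA$ be constant on each of two continua $K,K'$, with values differing by at least $1/2$. Then $d(K,K')\geq c\min(\diam K,\diam K')$, where $c$ depends only on an upper bound for $\cT(u)$.
\end{Claim}

For every $n$ with $d(K,K')\leq2^{-n}\leq\min(\diam K,\diam K')$, there is a vertex $x$ of level $n$ such that both continua meet $5B_x$. Lemma 2.2 bounds $\omega(x)$ from below. By (1) and Theorem 1.1, the number of such $n$ is at most $C\cT(u)$. This proves Claim 4.

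\begin{Claim}
$D$ is finite, and bounded on compact subsets of $\cY$.
\end{Claim}

Let $K_0,K_1$ be the preimages of disjoint continua of $\bar Z$, and let $v$ be as in Lemma 2.3. For $f\in\QI$, the function $v\circ f^{-1}$ lies in $\cA$ and has topological energy $\cT(v)$. So Claim 4 applies to $fK_0$ and $fK_1$, with a constant independent of $f$.

Take $a,a'\in K_0$ and distinct $b,b'\in K_1$. After composing $f$ with an element of $G$, the points $fa,fb,fb'$ are $c_1$-separated, with $c_1$ depending only on $G$. If $d(fa,fa')\leq c_1/2$, then $fa'$ is at distance at least $c_1/2$ from $fb$ and $fb'$. Otherwise both $fK_0$ and $fK_1$ have diameter at least $c_1/2$, and Claim 4 keeps $fa'$ away from $fK_1$. Thus $D((a,b,b'),(a',b,b'))$ is bounded in terms of $K_0$ and $K_1$.

As $\bar Z$ has no cut point, any two of three distinct points are joined by an arc missing the third. So the three points have closed connected neighborhoods, any two of which lie in a continuum disjoint from the third. Changing one entry at a time, we see that the preimage of the product of these neighborhoods has finite $D$-diameter. In particular, sliding one entry along an arc of $\bar Z$ missing the other two changes a triple by a finite $D$-distance.

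Such slides connect all unordered triples of $\bar Z$. To replace $a$ by $a'$ in $\{a,b,b'\}$, take an arc from $a$ to $a'$ missing $b'$. If it misses $b$, slide along it. If not, first slide $b$ to $a'$, and then slide $a$ to the former position of $b$. This proves Claim 5.

\medskip
Fix $\xi_0\in\cY$. Call $f$ {\it normalized} if $\pi(f\xi_0)$ is within $R$ of the identity.

\begin{Claim}
The triples $f\xi_0$, with $f$ normalized, lie in a compact subset of $\cY$.
\end{Claim}

They are uniformly separated. So if the claim fails, there are normalized $f_n$, and entries $a,b$ of $\xi_0$, such that $f_na$ and $f_nb$ converge to distinct points of one class $\Sigma$. Let $K_0\ni a$ and $K_1\ni b$ be preimages of disjoint nondegenerate continua of $\bar Z$, and let $v$ be as in Lemma 2.3.

Each $K_i$ contains two inequivalent points. By Claim 5, the diameters of the $f_nK_i$ are therefore bounded below. Both sets have distance tending to zero from $\Sigma$. The function $v\circ f_n^{-1}$ is constant on $\Sigma$, and this constant differs by at least $1/2$ from its value on $f_nK_0$ or on $f_nK_1$. This contradicts Claim 4, and proves Claim 6.

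\medskip
For $f\in\QI$ define $\hat f:G\to G$ by $\hat f(g)=\pi(fg\xi_0)$. It is at finite distance from any quasi-isometry inducing $f$. For a generator $s$ we have $d_G(\hat f(g),\hat f(gs))\leq D(\xi_0,s\xi_0)$, so the maps $\hat f$ are uniformly Lipschitz.

If $f$ is normalized, Claims 5 and 6 bound $D(f\xi_0,\xi_0)$. Applying $f^{-1}$, we see that $\pi(f^{-1}\xi_0)$ is bounded. For arbitrary $f$ and $g$, use this for the normalized map $\hat f(g)^{-1}fg$. It shows that $\widehat{f^{-1}}(\hat f(g))$ is at uniformly bounded distance from $g$. Hence the $\hat f$ are quasi-isometries with the same constants.
\end{proof}

\begin{Prop}
If $\bar Z$ has a cut point, then $G$ acts isometrically on a real tree, with no global fixed point and with null arc stabilizers.
\end{Prop}

\begin{proof}
The cut points of $\bar Z$ are the classes separating $Z$. They have more than one point, since $Z$ has no cut points.

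Papasoglu-Swenson [25] associate to a metric continuum a real tree, on which its homeomorphism group acts. The tree contains the cut points, with betweenness given by separation. An arc containing no cut point lies in the union of two edges. Each edge has a cut point as one endpoint, and the action is linear on edges. Let $T$ be the union of the arcs joining cut points in the tree of $\bar Z$. A subgroup fixing an arc of $T$ fixes a cut point, and so is null by Proposition 3.1.

We check that no $g\in G$ maps an arc of $T$ properly into itself. Otherwise, after replacing $g$ by $g^2$, there is a nondegenerate arc $[o,t]$ such that $go=o$ and $g^nt$ converges strictly monotonically to $o$. As the action is linear on edges, $(o,t]$ contains a cut point $\Sigma$. By the definition of $T$, there is a cut point $\Sigma'$ with $o\in[\Sigma',\Sigma]$. Then $g^n\Sigma$ separates $\Sigma$ from $\Sigma'$ in $Z$, for all $n\geq1$.

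Now $g$ has infinite order. The class $\Sigma$ is not $g$-invariant, so it contains neither fixed point of $g$. Hence $g^n\Sigma$ converges to the attracting fixed point $g^+$. But $Z-\{g^+\}$ contains an arc from $\Sigma$ to $\Sigma'$, which is a contradiction.

Next take a separating class $\Sigma$, and an element $g$ whose two fixed points lie in different components of $Z-\Sigma$. After passing to a power of $g$, the classes $g^n\Sigma$, $n\in\mathbb Z$, lie in order on a line of $T$ which $g$ translates. A fixed point of $g$ would lie beyond one end of this line, and then $g$ or $g^{-1}$ would map an arc properly into itself. So $G$ has no fixed point in $T$.

We conclude with a theorem of Levitt [17]. Suppose a finitely presented group acts on a real tree by homeomorphisms, with no fixed point, and no element maps an arc properly into itself. Then it acts isometrically on another real tree with no fixed point, and every subgroup fixing an arc of the new tree fixes an arc of the old one.
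\end{proof}

\begin{proof}[Proof of Theorems 1.2 and 1.3]
Assume that (1) and (2) fail. Then $G$ does not split over a finite or two-ended subgroup. By the theorems of Stallings, Swarup [27] and Bowditch [8], $Z$ is connected and has no local cut points. By Propositions 3.1 and 3.3, $\bar Z$ has more than one point and no cut point, so Proposition 3.2 applies.

Quasi-isometries of $G$ with given constants and the same boundary map are uniformly close. Hence $f\mapsto\hat f$ is a cobounded quasi-action of $\QI$, and it fixes no point at infinity. By Margolis [21], such a quasi-action on a proper non-elementary hyperbolic space is quasi-conjugate to an isometric action, either on a rank one symmetric space or on a locally finite graph. In the first case $G$ acts properly and cocompactly on the symmetric space. As $b_1^{(2)}(G)>0$, that space is $\mH^2$ (see [18]), which we have excluded. So $\QI$ acts on a locally finite graph $Y$ quasi-isometric to $G$, realizing every quasi-isometry. This proves Theorem 1.2.

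Let $\Gamma$ be quasi-isometric to $G$. Its left translations give a proper, cobounded quasi-action on $Y$, and a homomorphism $\Gamma\to\QI\to\mathrm{Aut}(Y)$. The resulting action is uniformly close to the quasi-action, so it is proper and cocompact. Modulo finite kernels, $\Gamma$ and $G$ are thus cocompact lattices in the same locally compact group. They are therefore measure equivalent, and their $L^2$-Betti numbers are proportional by Gaboriau [12].
\end{proof}

\subsection{Examples.}

We will use Serre's observation that finitely many elliptic isometries of a real tree have a common fixed point if their pairwise products are elliptic.

\begin{Cor}
Let $W$ be a Coxeter group on $n\geq4$ generators, with $4\leq m_{st}<\infty$ for all $s\neq t$. If
$$\sum_{\{s,t\}}\frac1{m_{st}}<n-2,$$
then $W$ is rigid.
\end{Cor}

\begin{proof}
The group is hyperbolic by Moussong's criterion, and its Davis complex has dimension two. So
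$$b_1^{(2)}(W)\geq-\chi(W)=\frac n2-1-\sum\frac1{2m_{st}}>0 .$$
It contains a hyperbolic triangle group of infinite index, which excludes (1). Serre's observation excludes (2).
\end{proof}

\begin{proof}[Proof of Theorem 1.4]
Over the free product $H*\langle a\rangle*\langle b\rangle*\langle c\rangle$, the relators of exponent $q$ have syllable length $2q$, and pieces have syllable length at most $3$. So the condition $C'(1/6)$ holds. The factors embed, and each of the $3k+3$ products appearing in these relators has order exactly $q$ (Lyndon-Schupp [19, Chapter V]). Moreover $G$ is hyperbolic relative to $H$. Hence it is hyperbolic, and $H$ is quasiconvex (Osin [23]). The assumption on $H$ excludes (1).

We now count dimensions, as in Peterson-Thom [26]. Let $V$ be the space of cocycles $G\to\ell^2G$ vanishing on $H$. Such a cocycle is determined by its values on $a,b,c$, each of which lies in a subspace of von Neumann dimension $1/2$. Each relator of exponent $q$ imposes a condition of dimension at most $1/q$. Therefore
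$$\dim V\geq\frac32-\frac{3k+3}q>1 .$$
Coboundaries have dimension one, so $b_1^{(2)}(G)>0$.

Restriction to $\Delta=\langle a,b,c\rangle$ is injective on $V$, while the closure of the coboundaries of $\Delta$ has dimension at most one. So $\Delta$ is not null. Neither is its finite index subgroup $\langle ab,bc\rangle$.

Let $G$ act isometrically on a real tree with null arc stabilizers. By Serre's observation, $\Delta$ fixes a point $o$. Suppose that $h_io\neq o$, and let $x\in\{a,b,c\}$. Since $xh_i$ is elliptic, the arcs from $o$ to $xh_io$ and from $o$ to $(xh_i)^{-1}o=h_i^{-1}o$ share an initial segment. So each of $a,b,c$ maps a short initial segment of $[o,h_io]$ onto the same initial segment of $[o,h_i^{-1}o]$. Then $\langle ab,bc\rangle$ fixes an arc, a contradiction. Hence $G$ fixes $o$. This excludes (2), and Theorem 1.2 applies.

For the last assertion, replace an arbitrary hyperbolic group by its free product with a closed hyperbolic surface group and an infinite cyclic group.
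\end{proof}

\section{Concluding remarks.}

The exponent $2$ is essential in the Cauchy-Schwarz inequality of Claim 2. For exponents $p>2$ the analogue of Theorem 1.1 fails on the boundary of $\mH^3$, where the quasi-isometry constants are unbounded.

For a $3$-dimensional chamber, the conclusion of Theorem 1.2 can also be reached through Thurston's hyperbolization theorem and [11]. For chambers of dimension at least $4$, the first $L^2$-Betti number is expected to vanish, and our method then gives nothing. So we do not settle the higher-dimensional case of Lafont's question. Since a perturbation of the metric can destroy symmetries, that question is best put as follows.

\vskip 5pt
\noindent{\bf Question:} Let $M$ be a compact negatively curved manifold of dimension at least $4$, with non-empty totally geodesic boundary. Is $\pi_1(M)$ rigid?
\vskip 5pt

Alternative (2) cannot simply be deleted from Theorem 1.2, as free groups show. However, the only failures of rigidity that we know within (2) come from splittings over finite or two-ended subgroups. The case our proof leaves open is that of a class separating a boundary which has no local cut points. Such a class can contain the boundary of an arbitrary hyperbolic group with $b_1^{(2)}=0$. Handling it seems to require a pattern rigidity theorem for that group.

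Finally, many two-dimensional groups lie just outside our hypothesis, having Euler characteristic zero. For background on the methods available in conformal geometry at infinity, see Bourdon's survey [4].

\vskip 5pt
\noindent{\bf Question:} Is a hyperbolic free-by-cyclic group rigid when its boundary has no local cut points?

\section{Bibliography.}

\begin{list}{}{\leftmargin=0pt \itemsep=2pt}
\item [] [1] Bonk, M. \& Kleiner, B. {\it Quasi-hyperbolic planes in hyperbolic groups}. Proc. Amer. Math. Soc. 133 (2005), pp. 2491--2494.

\item [] [2] Bonk, M., Kleiner, B. \& Merenkov, S. {\it Rigidity of Schottky sets}. Amer. J. Math. 131 (2009), pp. 409--443.

\item [] [3] Bonk, M. \& Merenkov, S. {\it Quasisymmetric rigidity of square Sierpi\'nski carpets}. Ann. of Math. 177 (2013), pp. 591--643.

\item [] [4] Bourdon, M. {\it Mostow type rigidity theorems}, in Handbook of Group Actions, Vol. IV, ALM 41, pp. 139--188.

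\item [] [5] Bourdon, M. \& Kleiner, B. {\it Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces}. Groups Geom. Dyn. 9 (2015), pp. 435--478.

\item [] [6] Bourdon, M. \& Pajot, H. {\it Rigidity of quasi-isometries for some hyperbolic buildings}. Comment. Math. Helv. 75 (2000), pp. 701--736.

\item [] [7] Bourdon, M. \& Pajot, H. {\it Cohomologie $\ell_p$ et espaces de Besov}. J. Reine Angew. Math. 558 (2003), pp. 85--108.

\item [] [8] Bowditch, B. {\it Cut points and canonical splittings of hyperbolic groups}. Acta Math. 180 (1998), pp. 145--186.

\item [] [9] Cohen-Steiner, D., Edelsbrunner, H., Harer, J. \& Mileyko, Y. {\it Lipschitz functions have $L_p$-stable persistence}. Found. Comput. Math. 10 (2010), pp. 127--139.

\item [] [10] Coornaert, M. {\it Mesures de Patterson-Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}. Pacific J. Math. 159 (1993), pp. 241--270.

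\item [] [11] Frigerio, R. {\it Commensurability of hyperbolic manifolds with geodesic boundary}. Geom. Dedicata 118 (2006), pp. 105--131.

\item [] [12] Gaboriau, D. {\it Invariants $\ell^2$ de relations d'\'equivalence et de groupes}. Publ. Math. IH\'ES 95 (2002), pp. 93--150.

\item [] [13] Ha\"issinsky, P. \& Luo, Y. {\it Quasisymmetric universality, quasi-isometric classification and topological rigidity of Kleinian groups}. Preprint, arXiv:2608.12287.

\item [] [14] Kapovich, M. \& Kleiner, B. {\it Hyperbolic groups with low-dimensional boundary}. Ann. Sci. \'Ecole Norm. Sup. 33 (2000), pp. 647--669.

\item [] [15] Lafont, J.-F. {\it Rigidity result for certain 3-dimensional singular spaces and their fundamental groups}. Geom. Dedicata 109 (2004), pp. 197--219.

\item [] [16] Lafont, J.-F. {\it Strong Jordan separation and applications to rigidity}. J. London Math. Soc. 73 (2006), pp. 681--700.

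\item [] [17] Levitt, G. {\it Non-nesting actions on real trees}. Bull. London Math. Soc. 30 (1998), pp. 46--54.

\item [] [18] L\"uck, W. {\it $L^2$-invariants: theory and applications to geometry and K-theory}. Springer-Verlag, Berlin, 2002.

\item [] [19] Lyndon, R. \& Schupp, P. {\it Combinatorial group theory}. Springer-Verlag, Berlin, 1977.

\item [] [20] Mackay, J. {\it Spaces and groups with conformal dimension greater than one}. Duke Math. J. 153 (2010), pp. 211--227.

\item [] [21] Margolis, A. {\it Discretisable quasi-actions I: topological completions and hyperbolicity}. Preprint, arXiv:2207.04401.

\item [] [22] Merenkov, S. {\it Local rigidity for hyperbolic groups with Sierpi\'nski carpet boundaries}. Compos. Math. 150 (2014), pp. 1928--1938.

\item [] [23] Osin, D. {\it Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}. Mem. Amer. Math. Soc. 179 (2006), no. 843.

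\item [] [24] Pansu, P. {\it M\'etriques de Carnot-Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}. Ann. of Math. 129 (1989), pp. 1--60.

\item [] [25] Papasoglu, P. \& Swenson, E. {\it From continua to $\mR$-trees}. Algebr. Geom. Topol. 6 (2006), pp. 1759--1784.

\item [] [26] Peterson, J. \& Thom, A. {\it Group cocycles and the ring of affiliated operators}. Invent. Math. 185 (2011), pp. 561--592.

\item [] [27] Swarup, G.A. {\it On the cut point conjecture}. Electron. Res. Announc. Amer. Math. Soc. 2 (1996), pp. 98--100.

\item [] [28] Xie, X. {\it Quasi-isometric rigidity of Fuchsian buildings}. Topology 45 (2006), pp. 101--169.
\end{list}

\end{document}
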